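\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\fE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\begin{center}
\Large Brownian scaling limit of planar random walks\\ in isotropic Dirichlet environment

\vspace{.8cm}

\begin{minipage}{14.5cm}
\footnotesize
For every $\alpha>0$, the random walk on $\Z^2$ in the i.i.d.\ Dirichlet environment with all weights equal to $\alpha$ converges, up to a time change, to planar Brownian motion. The convergence holds for the quenched law, in probability. It therefore holds for the oriented-edge reinforced random walk, however strong the reinforcement.
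\end{minipage}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Much of what is known about multidimensional random walks in i.i.d.\ random environment concerns walks with a preferred direction. When the law of the environment has the symmetries of the lattice, there is no such direction, and the basic question is whether the walk looks like Brownian motion from afar. In dimension $d\geq3$ this was proved for small perturbations of the simple random walk by Bricmont and Kupiainen~\cite{BK}; see also~\cite{SZ}, and~\cite{BZ,BB} for exit distributions. At strong disorder, the known proofs use a special structure, such as a vanishing local drift~\cite{Law,GZ,BD} or an explicit invariant measure~\cite{KT}. Dimension two is critical. The renormalization group computations of Luck~\cite{Luck} and Fisher~\cite{Fisher} predict that weak disorder still disappears at large scales, but only logarithmically.

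Dirichlet environments are a standard testing ground for such questions. Their annealed law is that of the oriented-edge reinforced random walk~\cite{ES}. Tournier~\cite{To} determined which moments of exit times from finite sets are finite, and used this to improve the ballisticity criterion of~\cite{ES}. Sabot's time reversal lemma then led to transience~\cite{Sa11} and to invariant measures for the environment seen from the particle~\cite{Sa13} in dimension $d\geq3$; see the survey~\cite{ST17}. The second tool cannot be expected in the symmetric planar case: Perrel and Sabot~\cite{PS} showed that no absolutely continuous invariant measure exists if the walk is recurrent.

In this article we identify the scaling limit of the planar trajectory, for equal weights of any size. It is Brownian motion. In particular, the limiting exit distributions are deterministic and conformally invariant. There is no smallness assumption on the disorder. The result covers the range $\alpha\leq1/6$, in which, by~\cite{To}, the time needed to leave a single edge is not even integrable. Traps of this kind act on the clock of the walk, and our statement concerns the trajectory up to time change.

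Time reversal enters the proof through one fact: large-scale averages of the logarithm of the invariant measure tend to zero. We derive it from a study of Doob transforms of the environment. The rest of the proof shows that this weak information suffices in the plane.

Section~\ref{sec:def} gives the definitions and the results. Section~\ref{sec:pi} deals with the invariant measure, and Section~\ref{sec:det} collects deterministic lemmas. Section~\ref{sec:base} proves convergence along one sequence of scales, and Section~\ref{sec:all} extends it to all scales.

\section{Definitions and statement of the results}\label{sec:def}

\subsection{Definition of the model}

We identify $\R^2$ with $\C$, so that $e_1=1$ and $e_2=\ii$; a dot denotes the real scalar product. Fix $\alpha>0$. Under $\bP$, let $(\gamma_{xy})$ be independent Gamma variables of shape $\alpha$, indexed by the oriented nearest-neighbour edges of $\Z^2$. Set
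$$\gamma_x=\sum_y\gamma_{xy},\qquad \omega_{xy}=\gamma_{xy}/\gamma_x,\qquad \eta_{xy}=\log\gamma_{xy}-\bE\log\gamma_{xy}.$$
The vectors $(\omega_{xy})_y$ are i.i.d.\ with Dirichlet law of parameter $(\alpha,\alpha,\alpha,\alpha)$. We write $P_{x,\omega}$ for the law of the Markov chain $(X_k)$ started at $x$ with these transition probabilities. The {\bf annealed law} $P_x=\bE P_{x,\omega}$ is that of the walk which chooses each outgoing edge with probability proportional to $\alpha$ plus the number of earlier crossings of that oriented edge.

Let $T_A$ be the exit time from $A$, $H_w$ the hitting time of $w$, and $G_A$ the Green function of the walk killed at $T_A$. Put $D(z,n)=\{x\in\Z^2:|x-z|<n\}$ and $U_L=\Z^2\cap[-L,L]^2$. A function $u$ is {\bf harmonic} at $x$ if $\sum_y\omega_{xy}u(y)=u(x)$. If $u$ is harmonic in a finite set, each site $x$ of the set is joined to the outside by a path on which $u\geq u(x)$. We call this the maximum principle. Finally, $\nabla u(x)=(u(x+e_1)-u(x),\,u(x+e_2)-u(x))$. Constants $c,C$ may depend on $\alpha$ and change from line to line.

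\subsection{Convergence to Brownian motion}

The distance between two curves is the infimum of their uniform distance over all increasing parametrizations by $[0,1]$. Let $O\subset\C$ be a bounded Jordan domain. Denote by $X^{n,O}$ the linear interpolation of $(X_k/n)_{k\leq T_{nO}}$, and by $B^{z,O}$ a planar Brownian motion started at $z$ and stopped on leaving $O$.

\begin{thm}\label{thm:main}
For every $\alpha>0$, every bounded Jordan domain $O$ and every bounded continuous function $F$ on the space of curves,
$$\max_{x\in nO\cap\Z^2}\big|E_{x,\omega}[F(X^{n,O})]-E[F(B^{x/n,O})]\big|\xrightarrow[n\to\infty]{}0\qquad\text{in $\bP$-probability.}$$
\end{thm}

Two consequences are immediate.

\begin{cor}
Let $\alpha>0$ and $0\in O$.
\begin{enumerate}
\item The law of $X_{T_{nO}}/n$ under $P_{0,\omega}$ converges weakly, in $\bP$-probability, to the harmonic measure of $O$ seen from $0$.
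\item For the oriented-edge reinforced random walk with initial weight $\alpha$, the curve $X^{n,O}$ converges in law to $B^{0,O}$.
\end{enumerate}
\end{cor}

It will be enough to control two moments. For $k=1,2$ and $T=T_{D(z,n)}$, let
$$\err_k(z,n)=n^{-k}\max_{x\in D(z,n)}\big|E_{x,\omega}[(X_T-z)^k]-(x-z)^k\big|,$$
where powers are taken in $\C$, and let $\err=\max(\err_1,\err_2)$. These quantities depend only on the environment in $D(z,n)$.

\begin{thm}\label{thm:err}
For every $\alpha>0$, $\err(0,n)\to0$ in $\bP$-probability.
\end{thm}

The expectation in the definition of $\err_k$ is harmonic in $x$. By optional stopping, for $x\in D(z,n)$, $|z'-z|\leq n$ and any stopping time $\tau\leq T$,
\begin{equation}\label{eq:stop}
\big|E_{x,\omega}[(X_\tau-z')^k]-(x-z')^k\big|\leq6n^k\err(z,n),\qquad k=1,2.
\end{equation}
In particular,
\begin{equation}\label{eq:inherit}
\err(z',n')\leq6(n/n')^2\err(z,n)\qquad\text{if }|z'-z|+n'\leq n.
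\end{equation}

\subsection{Time reversal}

For a square $U\subset\Z^2$, let $\pi=\pi_U$ be the solution of
\begin{equation}\label{eq:adj}
\pi(y)\gamma_y=\sum_x\pi(x)\gamma_{xy}\quad(y\in U),\qquad\pi=1\text{ outside }U.
\end{equation}
If walkers are sent into $U$ through each entering edge $e$ with intensity $\gamma_e$ and are killed on leaving, then $\pi(y)\gamma_y$ is their mean number of visits to $y$. Set $\check\gamma_{xy}=\gamma_{yx}\pi(y)/\pi(x)$, and define $\check\omega,\check\eta$ accordingly.

\begin{lem}[Sabot]\label{lem:rev}
The family $\check\gamma$ has the same law as $\gamma$.
\end{lem}

Indeed, on a finite strongly connected directed graph in which the incoming and outgoing weights agree at each vertex, the time reversal of a Dirichlet environment is a Dirichlet environment with the reversed weights. This is~\cite[Lemma~1]{Sa11}; the proof by cycles in~\cite{ST11} also covers multiple edges. Apply it after merging $U^c$ into one vertex. The total rates out of the vertices are independent of the transition probabilities and are unchanged by the reversal, which gives the lemma.

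Note that $\check\gamma_x=\gamma_x$ for $x\in U$, and that
\begin{equation}\label{eq:grad}
\log\pi(y)-\log\pi(x)=\check\eta_{xy}-\eta_{yx}.
\end{equation}
If a function $g$ satisfies the first equation of~\eqref{eq:adj} at $y\in U$, then $g/\pi$ is $\check\omega$-harmonic at $y$.

We shall use the bound $\bE e^{\lambda\eta_e}\leq e^{C\lambda^2}$ for $|\lambda|\leq\alpha/2$, and the relative entropy inequality
\begin{equation}\label{eq:ent}
\int Y\,d\nu\leq\frac1\lambda\Big(\Ent(\nu\,|\,\nu')+\log\int e^{\lambda Y}d\nu'\Big),\qquad\lambda>0.
\end{equation}

\section{Fluctuations of the invariant measure}\label{sec:pi}

Summing~\eqref{eq:grad} along a flow, as in~\cite{Sa13}, shows that $\log\pi$ fluctuates no more than a Gaussian free field. We need to replace the variance of this field by an arbitrarily small one. To do so, we subtract from both terms in~\eqref{eq:grad} a quantity which can be read off equally well from $\gamma$ and from $\check\gamma$.

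\subsection*{Invariants of Doob transforms}

For a square $B$, let $I_B(\gamma)$ consist of the rates $(\gamma_x)_{x\in B}$ and of the family $(\log\gamma_{xy})_{x,y\in B}$ modulo gradients $\varphi(y)-\varphi(x)$. Sums of $\eta$ along oriented cycles in $B$ are functions of $I_B$, and so is $I_{B'}$ for $B'\subset B$. If $I_B(\tilde\gamma)=I_B(\gamma)$, then
\begin{equation}\label{eq:doob}
\tilde\omega_{xy}/\omega_{xy}=\tilde\gamma_{xy}/\gamma_{xy}=e^{\varphi(y)-\varphi(x)}\qquad(x,y\in B)
\end{equation}
for some $\varphi$, and $e^\varphi$ is $\omega$-harmonic at the interior sites of $B$. For $B$ of side $\ell$, let
$$A_B=\frac1\ell\sum_{x\in B}\eta_{x,x+e_1},\qquad S_B=A_B-\bE[A_B\,|\,I_B],\qquad r(\ell)=\bE[S_B^2].$$
If a square $B$ of side $K\ell$ is tiled by blocks $b$ of side $\ell$, then $K^{-1}\sum_bS_b$ has variance $r(\ell)$ and differs from $A_B$ by a function of $I_B$. Therefore
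\begin{equation}\label{eq:pyth}
\Big\|\bE\Big[K^{-1}\sum_bS_b\,\Big|\,I_B\Big]\Big\|_2^2=r(\ell)-r(K\ell).
\end{equation}

\begin{prop}\label{prop:r}
The sequence $r(2^k)$ decreases to $0$.
\end{prop}

The idea is as follows. If the limit were positive, the invariants could not detect a uniform drift, because in the plane a uniform drift on a square is part of a circulation in a larger square. A typical environment would then carry a positive harmonic function which grows steeply in one direction. This would prevent the walk from moving in that direction, contrary to symmetry.

\begin{proof}
By~\eqref{eq:pyth}, $r(2^k)$ decreases to some $r_\infty$. Suppose $r_\infty>0$. We choose three large powers of two: first $t$, then $\ell$, then $L=K\ell$, each large enough in terms of the previous ones. The constants $c,C$ do not depend on them. Let $V=[0,L)^2$ and $V'=[-L,3L)^2$, tiled by blocks $b$ of side $\ell$, and set
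$$\Sigma=K^{-1}\sum_{b\subset V}S_b,\qquad\Sigma'=K^{-1}\sum_{b\subset V'\setminus V}S_b,\qquad d\bP_s=\frac{e^{s\Sigma}}{\bE e^{s\Sigma}}\,d\bP .$$
Each $S_b$ has some exponential moments, so $\bE e^{s\Sigma}\leq e^{Cs^2}$ for $|s|\leq2t$. By~\eqref{eq:pyth},
$$\|\bE[\Sigma+\Sigma'\,|\,I_{V'}]\|_2\leq\delta:=4\sqrt{r(\ell)-r_\infty}.$$

\emph{Step 1: the invariants do not see the tilt.} The edges occurring in $A_V$ form $L$ horizontal paths. Close them into oriented cycles by $L$ disjoint nested paths which pass above $V$, stay in $V'$, and use only edges with tail outside $V$. Let $\Gamma$ be $L^{-1}$ times the sum of $\eta$ over these $O(L^2)$ new edges. Then $\Sigma+\Gamma$ is a function of $I_{V'}$.

Let $F$ be a function of $I_V$ with $|F|\leq1$, and let $0\leq s\leq t$. As $Fe^{s(\Sigma+\Gamma)}$ is a function of $I_{V'}$,
$$\big|\bE[Fe^{s(\Sigma+\Gamma)}(\Sigma+\Sigma')]\big|\leq\delta e^{Ct^2}.$$
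The pairs $(F,\Sigma)$ and $(\Gamma,\Sigma')$ are independent. Dividing by $\bE e^{s\Sigma}\,\bE e^{s\Gamma}\geq1$ gives $|\bE_s[F\Sigma]+c_s\bE_s[F]|\leq\delta e^{Ct^2}$, where $c_s$ does not depend on $F$. Comparison with $F=1$ yields
$$\Big|\frac d{ds}\bE_s[F]\Big|=|\Cov_s(F,\Sigma)|\leq2\delta e^{Ct^2}.$$
Hence $Z=\bE[d\bP_t/d\bP\,|\,I_V]$ satisfies $\bE|Z-1|\leq2t\delta e^{Ct^2}$. By Jensen's inequality, $\|(-\log Z)_+\|_2\leq Ct^2$. So for $\ell$ large, $\bE[-\log Z]\leq\log2+Ct^2\,\bP(Z<1/2)^{1/2}\leq1$.

\emph{Step 2: a steep harmonic function.} Sample $\gamma$ from $\bP$, then $\tilde\gamma$ from $\bP_t$ conditioned on $I_V(\tilde\gamma)=I_V(\gamma)$. The law of $\tilde\gamma$ has entropy $\bE[-\log Z]\leq1$ relative to $\bP_t$. Let $\varphi$ be given by~\eqref{eq:doob}. We write $\fE$ for the joint expectation, and $\varphi(Q)$ for the average of $\varphi$ over a set $Q$.

Under $\bP_t$ the blocks of $V$ are independent, each being tilted by $e^{(t/K)S_b}$, and $t/K$ is as small as we wish. Define $\mu\in\R^2$ by $\mu_i=\ell^{-2}\sum_{x\in b}\bE_t\eta_{x,x+e_i}$. Since $\Cov(A_b,S_b)=r(\ell)$, expansion in $t/K$ gives $L\mu_1=tr(\ell)+o(1)$ and $L|\mu_2|\leq Ct$. Thus
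$$ct\leq L|\mu|\leq Ct.$$
For the same reason, $\log\bE_t\exp\sum_e\theta_e(\eta_e-\bE_t\eta_e)\leq C\sum_e\theta_e^2$ whenever $\max|\theta_e|\leq L^{-1/2}$.

Let $m_j=2^{-j}L/t$, for those $j\geq0$ with $m_j\geq\sqrt L$. Let $Q$ and $Q'=Q+ke_i$ be dyadic squares of side $m_j$ in $V$. Summing along straight lines, we get $\varphi(Q')-\varphi(Q)=\sum_e\theta_e(\tilde\eta_e-\eta_e)$ with $|\theta_e|\leq1/m_j$ and $\sum\theta_e^2\leq L/m_j$. Moreover $\bE_t\sum\theta_e\eta_e=k\mu_i$, because $\ell$ divides $m_j$. Apply~\eqref{eq:ent} with $\lambda=(m_j/L)^{1/2}$, bounding the exponential of a maximum by a sum. With $z_Q$ the centre of $Q$, we obtain
\begin{equation}\label{eq:squares}
\fE\max_{Q,Q'}\big|\varphi(Q')-\varphi(Q)-\mu\cdot(z_{Q'}-z_Q)\big|\leq C(2^jt)^{1/2}\log(2^jt)\leq C(2^jt)^{2/3},
\end{equation}
the maximum being over all pairs of dyadic squares of side $m_j$ in $V$.

\emph{Step 3: the values of $\varphi$ along the walk.} Let $x$ be an independent uniform site of a dyadic square $Q_0$ of side $m_0$ at the centre of $V$. Run the walk from $x$ in $\omega$. For $R\leq L/4$, let $\tau_R$ be the first time at which $|X_k-x|_1=R$, and set
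$$\Delta(R)=\fE[\varphi(x)-\varphi(X_{\tau_R})].$$
As $e^{\varphi(X_k)}$ is a martingale, $\Delta$ is nonnegative and nondecreasing, and
\begin{equation}\label{eq:max}
\fE\max_{\sigma\leq k\leq\tau_R}\big(\varphi(X_k)-\varphi(X_\sigma)\big)\leq1
\end{equation}
for every stopping time $\sigma\leq\tau_R$. Summing $|\eta_e|+|\tilde\eta_e|$ over $V$ gives $\Delta(R)\leq CL^2$. By~\eqref{eq:doob}, the log-likelihood ratio of the stopped path under $\omega$ and $\tilde\omega$ is $\varphi(x)-\varphi(X_{\tau_R})$. By the chain rule and convexity of entropy, the law of $(\tilde\gamma,(X_k)_{k\leq\tau_R})$ has entropy at most $1+\Delta(R)$ relative to the following reference law: an environment of law $\bP_t$, with a walk in that same environment started uniformly in $Q_0$.

Fix $j$ and $R\geq8m_j$, and write $m=m_j$, $\tau=\tau_R$. We select $m$ sites of the path by a rule depending on the path only. Suppose that $X_\tau-x$ is in the first quadrant; the other cases are reflections of this one. The final piece of the path within $\ell^\infty$-distance $2m$ of $X_\tau$ meets all the rows, or all the columns, of some dyadic band of width $m$. Say it meets the rows. In each of them select the rightmost site visited up to time $\tau$. (For columns, select the highest.) Let $\psi$ be the average of $\varphi$ over these $m$ sites. They are within distance $Cm$ of $X_\tau$, because the path lies below the diagonal line through $X_\tau$. They are also at $\ell^1$-distance at least $R-4m$ from $x$.

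Choose a dyadic square $Q$ of side $m$ in the same band, to the right of the selected sites and within distance $Cm$ of $X_\tau$. Summing~\eqref{eq:doob} along leftward edges gives
$$\psi-\varphi(Q)=Y(\tilde\gamma)-Y(\gamma),\qquad Y(\gamma)=\sum_e\theta_e\eta_e .$$
Here $\theta$ is determined by the path, $|\theta_e|\leq1/m$, and the sum involves only edges within distance $Cm$ of $Q$ \emph{whose tails have not been visited}. Given the path, these $\eta_e$ are i.i.d.\ with their original law. So $\fE|Y(\gamma)|\leq C$.

Under the reference law, the expectation of $e^{64|Y|}$ is at most $C(L/m)^2$. To see this, fix the value of $Q$ and remove the tilt from the blocks within distance $Cm$ of $Q$. The corresponding density has second moment at most $\exp(Ct^2m^2/L^2)\leq C$. Without this tilt, the variables in $Y$ are again i.i.d.\ given the path. The Cauchy--Schwarz inequality bounds the contribution of each $Q$ by $C$, as claimed.

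Now~\eqref{eq:ent} gives $\fE|Y(\tilde\gamma)|\leq\Delta(R)/64+C\log(L/m)$. Since $Q_0$ is a union of squares of side $m$ and $|\mu|m_0\leq C$, we deduce from~\eqref{eq:squares} that
\begin{equation}\label{eq:path}
\fE\big|\psi-\varphi(Q_0)-\mu\cdot(X_{\tau_R}-x)\big|\leq\Delta(R)/64+C(2^jt)^{2/3}.
\end{equation}

\emph{Step 4: the contradiction.} Let $R_0=L/8$ and $R_{j+1}=R_j+4m_j$. The sites selected with parameters $(j,R_{j+1})$ are not visited before $\tau_{R_j}$. So $\fE\psi\leq\fE\varphi(X_{\tau_{R_j}})+1$ by~\eqref{eq:max}. Also $\fE\varphi(x)=\fE\varphi(Q_0)$, and $\fE[X_{\tau_R}-x]=0$ by symmetry. Hence~\eqref{eq:path} gives
$$\Delta(R_j)\leq\Delta(R_{j+1})/64+C(2^jt)^{2/3}.$$
Iterating until $m_j$ is of order $\sqrt L$, we find $\Delta(R_0)\leq Ct^{2/3}+Ct^6L^{-3}L^2\leq Ct^{2/3}$.

Use~\eqref{eq:path} and~\eqref{eq:max} with $j=0$ and $R=8m_0$. They give $\fE(\varphi(Q_0)-\varphi(x))_+\leq Ct^{2/3}$. This variable has mean zero, so $\fE|\varphi(Q_0)-\varphi(x)|\leq Ct^{2/3}$. Use them once more with $j=0$ and $R=R_0$:
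$$\fE\big(\mu\cdot(X_{\tau_{R_0}}-x)\big)_+\leq\fE(\psi-\varphi(x))_++Ct^{2/3}\leq Ct^{2/3}.$$
The law of $X_{\tau_{R_0}}-x$ is invariant under quarter turns, so the left side is at least $c|\mu|L\geq ct$. This is impossible for $t$ large.
\end{proof}

\subsection*{Averages of $\log\pi$}

For an integer $n\geq1$, let $\kappa_n(k)=(n-|k|)_+/n^2$. We denote by $\langle f\rangle_{n,w}=\sum_x\kappa_n(x_1)\kappa_n(x_2)f(w+x)$ the corresponding average of $f$ around $w\in\Z^2$.

\begin{prop}\label{prop:pi}
For every $\eps>0$ there is $C_\eps$ such that, for all $L$, $w$, $n\geq C_\eps$ and $|\lambda|\leq n/C_\eps$,
$$\log\bE\exp\big(\lambda\langle\log\pi_{U_L}\rangle_{n,w}\big)\leq\lambda^2\big(\eps\log(2+L/n)+C_\eps/n\big).$$
\end{prop}

In particular, $\langle\log\pi_{U_L}\rangle_{n,w}\to0$ in probability when $n\to\infty$ with $L/n$ bounded.

\begin{proof}
Let $\delta>0$. By Proposition~\ref{prop:r}, there are $\ell\geq\delta^{-2}$ and, for each block $b$ of side $\ell$, a bounded centred function $F_b$ of $I_b$ with $\|A_b-F_b\|_2\leq\delta$. We take the $F_b$ to be translates of each other. If $b\subset U$, then $I_b(\check\gamma)$ is a function of $I_b(\gamma)$ which does not depend on $U$. We may thus write $F_b(\check\gamma)=F_b^*(\gamma)$. With $A_b^*=\ell^{-1}\sum_{x\in b}\eta_{x+e_1,x}$, equation~\eqref{eq:grad} becomes
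\begin{equation}\label{eq:block}
\frac1\ell\sum_{x\in b}\nabla_1\log\pi_U(x)=(A_b-F_b)(\check\gamma)-(A_b^*-F_b^*)(\gamma).
\end{equation}
Take first $U=b$. As $\log\pi_b$ vanishes outside $b$, the sum on the left is minus the sum of $\nabla_1\log\pi_b$ over the $\ell$ sites just to the left of $b$. By~\eqref{eq:grad} and Lemma~\ref{lem:rev}, the left side has $L^2$ norm at most $C\ell^{-1/2}$. Hence $\|A_b^*-F_b^*\|_2\leq C\delta$. Both terms on the right of~\eqref{eq:block} are centred and have some exponential moments. Their log-Laplace transforms at $s$ are therefore at most $C\delta^2s^2$, for $|s|$ small in terms of $\delta$. The direction $e_2$ is treated in the same way.

Changing $\kappa_n$ into $\kappa_{2n}$ one coordinate at a time and summing by parts, we can write $\langle f\rangle_{n,w}-\langle f\rangle_{2n,w}=\sum_x\theta^n(x)\cdot\nabla f(x)$. Here $\theta^n$ is supported within distance $Cn$ of $w$, $|\theta^n|\leq C/n$ and $|\nabla\theta^n|\leq C/n^2$. The function $\log\pi$ has finite support, so summing over $n,2n,4n,\dots$ gives
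$$\langle\log\pi\rangle_{n,w}=\sum_{x\in U_{L+1}}\theta(x)\cdot\nabla\log\pi(x),\qquad|\theta(x)|\leq\frac C{n+|x-w|},\quad|\nabla\theta(x)|\leq\frac C{(n+|x-w|)^2}.$$
Tile the plane by blocks of side $\ell$. Let $\bar\theta$ be the block average of $\theta$ on the blocks contained in $U_L$, and $0$ elsewhere. Then $\sum|\bar\theta|^2\leq C\log(2+L/n)$ and $\sum_{U_{L+1}}|\theta-\bar\theta|^2\leq C_\delta/n$. Use~\eqref{eq:block} for the part $\bar\theta$ and~\eqref{eq:grad} for the part $\theta-\bar\theta$. After splitting the blocks into four classes of non-adjacent blocks, we obtain a bounded number of sums, each with independent terms. H\"older's inequality gives the result with $\eps=C\delta^2$.
\end{proof}

\subsection*{A net on which $\pi$ is subpolynomial}

\begin{lem}\label{lem:net}
Let $\eps,M>0$. There is $n_0$ such that, for large $L$ and $\pi=\pi_{U_L}$, the following holds with probability at least $1-L^{-M}$. Tile the plane by cells of side $n_0$. For each cell meeting $U_{2L}$, the rectangle formed by this cell and its left and right neighbours contains a full row whose sites $x$ satisfy
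$$\pi(x),\ \gamma_{xy}\in[L^{-\eps},L^\eps]\qquad\text{for all neighbours $y$ of $x$.}$$
The corresponding vertical rectangle contains a full column with the same property.
\end{lem}

\begin{proof}
Fix a rectangle. The sum of $|\log\gamma_e|$ over the edges with tail in a given row exceeds $\frac\eps3\log L$ with probability $O(L^{-\alpha\eps/6})$. The rows are independent, so this happens to half of them or more with probability $O(L^{-\alpha\eps n_0/12})$. The same is true for $\check\gamma$. Outside these events some row satisfies both bounds, and $\log\pi$ oscillates by at most $\frac{2\eps}3\log L$ along it.

It remains to bound the average of $\log\pi$ over each row. By~\eqref{eq:grad}, its difference with $\langle\log\pi\rangle_{n_0,w}$, for $w$ in the cell, is a linear form in $O(n_0^2)$ variables $\eta_e,\check\eta_e$ with coefficients at most $C/n_0$. Take $\lambda=3(M+4)/\eps$. By Proposition~\ref{prop:pi} and the Cauchy--Schwarz inequality, for $n_0$ large the Laplace transform of the row average at $\pm\lambda$ is $O(L)$. So the average exceeds $\frac\eps3\log L$ in absolute value with probability $O(L^{-M-3})$. A union bound concludes.
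\end{proof}

On this event, choose one such row and one such column for each cell, and call their union the {\bf net}. The segments chosen for neighbouring cells cross each other. Each site is surrounded by a rectangular circuit of the net, of size at most $3n_0$. Put
$$\En(u)=\sum_{x\in U_L}\sum_y\pi(x)\gamma_{xy}\,(u(y)-u(x))^2 .$$
Let $A\subset U_{L+1}$, and let $u$ be harmonic at the sites of $U_L$ which are off the net and within distance $10n_0$ of $A$. Suppose that $A\subset U_{L/2}$ or that $u$ vanishes outside $U_L$. By the maximum principle, $|\nabla u(x)|$ is bounded for $x\in A$ by twice the oscillation of $u$ on the nearby part of the net. Hence
\begin{equation}\label{eq:energy}
\sum_{x\in A}|\nabla u(x)|^2\leq CL^{2\eps}\,\En(u).
\end{equation}
Here, and whenever the net is used, $C$ may depend on $n_0$.

Let $u_w(x)=P_{x,\omega}(H_w<T_{U_L})$. The flow $\pi(x)\gamma_{xy}$ has no divergence in $U_L$, so summation by parts gives $\En(u_w)\leq2\pi(w)\gamma_w/G_{U_L}(w,w)$. We draw two consequences. First, any function equal to $1$ at a site and to $0$ outside $U_L$ has $\sum|\nabla u|^2\geq c/\log L$. Thus
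\begin{equation}\label{eq:green}
G_{U_L}(w,w)\leq CL^{4\eps}\log L\qquad\text{for $w\in U_L$ in the net.}
\end{equation}
Second, $\pi(w)\gamma_w/G_{U_L}(w,w)$ is the intensity of the entering walkers that hit $w$. If $w\in U_{L/2}$, they all visit the circuit around $w$, so this intensity is at most $CL^{2\eps}$. Using~\eqref{eq:energy} away from $w$, and $0\leq u_w\leq1$ near $w$, we get
\begin{equation}\label{eq:uw}
\sum_x|\nabla u_w(x)|^2\leq CL^{4\eps}\qquad\text{for all }w\in U_{L/2}.
\end{equation}

\section{Deterministic lemmas}\label{sec:det}

In this section the environments are fixed, with positive transition probabilities.

\begin{lem}\label{lem:conv}
Consider a sequence of environments and of radii $n\to\infty$ with $\err(0,n)\to0$, and starting points with $x_n/n\to x$, $|x|<1$. After a time change, $X/n$ converges in law to Brownian motion started at $x$, up to the exit from any disc $\{|z|<a\}$ with $a<1$.
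\end{lem}

\begin{proof}
Choose $\rho\to0$ with $\rho n\to\infty$ and $\err(0,n)=o(\rho^2)$. Observe $X/n$ each time it has moved by $\rho$. By~\eqref{eq:stop}, given the past, each increment $Z$ satisfies $|Z|=\rho(1+o(1))$, $E[Z]=o(\rho^2)$ and $E[Z^2]=o(\rho^2)$. Its covariance matrix is thus $\frac{\rho^2}2(\mathrm{Id}+o(1))$. Give each increment the duration $\rho^2/2$ and apply the functional central limit theorem for martingales.
\end{proof}

\begin{lem}\label{lem:reg}
There are absolute constants $\eps_0,c_0,\lambda\in(0,1/4)$ such that, if $m$ is large and $\err(z,m)\leq\eps_0$, then:
\begin{enumerate}
\item[(a)] From any site of $D(z,m/2)$, with probability at least $c_0$, the walk traces a circuit around $D(z,m/2)$ before leaving $D(z,m)$. Every $u\geq0$ harmonic in $D(z,m)$ satisfies $u(x)\geq c_0u(y)$ for $x,y\in D(z,m/2)$.
\item[(b)] Every $u$ harmonic in $D(z,m)$ satisfies $\osc_{D(z,\lambda m)}u\leq\lambda^{0.9}\osc_{D(z,m)}u$.
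\item[(c)] From any site within distance $1$ of the circle of centre $z$ and radius $\lambda m$, the walk leaves $D(z,m)$ before hitting $D(z,\lambda^2m)$ with probability at least $2/5$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to check each property eventually along any sequence with $m\to\infty$ and $\err(z,m)\to0$. Lemma~\ref{lem:conv} gives (c), since the Brownian probability is $1/2$; the last stretch near the outer circle is handled by~\eqref{eq:stop} with $k=1$, which gives $E|X_T-x|^2=m^2-|x-z|^2+o(m^2)$. Lemma~\ref{lem:conv} also gives the first part of (a), by considering a neighbourhood of a self-crossing curve. The circuit meets the path from $y$ to the boundary on which $u\geq u(y)$, which proves the Harnack inequality.

By~\eqref{eq:inherit}, (a) eventually holds in all discs of any fixed smaller relative size. So harmonic functions with values in $[0,1]$ are asymptotically equicontinuous on compact subsets after rescaling. Their limits have the mean value property by Lemma~\ref{lem:conv}, and hence oscillate by at most $C\lambda$ on the disc of radius $\lambda$. This gives (b) for $\lambda$ small.
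\end{proof}

We fix $\lambda$ so small that, in addition, $\lambda^{0.01}\leq2/3$.

Call a site $y$ {\bf $(n,\delta)$-regular} if there is a stopping time $\tau$, possibly randomized, such that under $P_{y,\omega}$
$$|X_\tau-y|\geq n/2,\qquad\max_{k\leq\tau}|X_k-y|\leq3n,\qquad|E_{y,\omega}[(X_\tau-y)^k]|\leq\delta n^k\quad(k=1,2).$$

\begin{lem}\label{lem:steps}
Let $\eps>0$, let $N$ be large in terms of $\eps$, and let $n\geq1$. If all sites of $D(0,2Nn)$ outside some disc of radius $10n$ are $(n,N^{-2})$-regular, then $\err(0,Nn)\leq\eps$.
\end{lem}

\begin{proof}
Take $Nn$ as unit of length. Let $\rho=1/N$, $\beta=\rho^{1/10}$ and $s=\rho^{1/5}$. Let $z$ be the centre of the exceptional disc; we may assume $|z|\leq3$. Let $f(y)$ be plus or minus the real or imaginary part of $y$ or $y^2$, and set
$$F(y)=f(y)-\beta\log|y-z|-\beta|y|^2,\qquad a=f(z)-\beta\log(2s)-\beta|z|^2 .$$
For $|y|<2$ and $|y-z|\geq s$, Taylor's formula gives
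$$E_{y,\omega}F(X_\tau)-F(y)\leq-\beta\rho^2/4+C\rho^3(1+\beta s^{-3})\leq0.$$
Since $\beta\gg s$, we have $F\geq a$ for $|y-z|\leq3s/2$, and $F\leq a$ for $5s/2\leq|y-z|\leq4s$. Let $\bar F=\min(F,a)$ on $\{|y-z|\leq3s\}$, and $\bar F=F$ elsewhere. Observe the walk at the successive times $\tau$, using a single step instead when it is within distance $s$ of $z$. Along these observations $\bar F$ is a supermartingale, and $|\bar F-f|\leq C\beta\log N$. Stop at the first observation at or after the exit time $T$ from the unit disc. This gives $E_{x,\omega}f(X_T)\leq f(x)+C\beta\log N$.
\end{proof}

\section{Convergence along a sequence of scales}\label{sec:base}

\begin{prop}\label{prop:base}
There is a sequence $n\to\infty$ along which $\err(0,n)\to0$ in probability.
\end{prop}

For $a>0$, let $\mathcal B_L(a)$ be the event that
$$P_{x,\omega}(H_w<T_{U_L})>L^{-a}\quad\text{for some }x,w\in U_L\text{ with }|x-w|\geq L^{1/10}.$$
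We distinguish two cases, and need not decide which one occurs. If distant sites are hard to hit, each has little influence and the exit law concentrates. Otherwise a hitting probability provides a nontrivial harmonic function of small energy, and such a function is nearly affine at many scales.

\subsection*{First case (distant sites are hard to hit)}

Assume that, for some $a\in(0,1/10)$, $\bP(\mathcal B_L(a))\leq L^{-10}$ for infinitely many $L$. We work along these $L$, and apply Lemma~\ref{lem:net} with $\eps=a/10$ and $M=10$. Write $T=T_{U_L}$ and $G=G_{U_L}$. Let $h(x)=E_{x,\omega}f(X_T/L)$, where $f(z)$ is the real or imaginary part of $z$ or $z^2$. Then
$$J_{wy}:=\frac{\partial h(x)}{\partial\eta_{wy}}=G(x,w)\,\omega_{wy}\,(h(y)-h(w)).$$
We always have $|J_{wy}|\leq C$, since $\omega_{wy}|h(y)-h(w)|\leq C/G(w,w)$.

Suppose that the net exists and $\mathcal B_L(a)$ fails, and let $|w-x|\geq2L^{1/10}$. For the walk from $w$, let $\sigma$ be the first positive time at which it is at $w$, on the circuit around $w$, or outside $U_L$. Then $J_{wy}=G(x,w)E_{w,\omega}[h(X_\sigma)-h(w);X_1=y]$, so
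$$\sum_yJ_{wy}^2\leq\Big(G(x,w)P_{w,\omega}(X_\sigma\neq w)\Big)\Big(G(x,w)E_{w,\omega}[(h(X_\sigma)-h(w))^2]\Big).$$
The first factor is at most $P_{x,\omega}(H_w<T)$ plus the mean number of visits to the circuit. By~\eqref{eq:green}, it is at most $CL^{-a+4\eps}\log L$. The second factor is at most the mean quadratic variation which the martingale $h(X_k)$, started at $x$, accumulates inside the circuit. Its sum over $w$ is at most $C$. Therefore, outside an event of probability $2L^{-10}$,
$$\sum_{|w-x|\geq2L^{1/10}}\ \sum_yJ_{wy}^2\leq L^{-a/2}.$$

The law of $\eta_e$ is log-concave on $\R$, so it satisfies a Poincar\'e inequality~\cite{Bob}, and so do its products, with the same constant. Let $F_x$ be a conditional median of $h(x)$ given the environment in $D(x,2L^{1/10})$. Put $\delta=1/\log L$ and $v_k=\bP(h(x)>F_x+k\delta)$. Apply the Poincar\'e inequality, conditionally, to $\min\{1,((h(x)-F_x)/\delta-k)_+\}$. This gives
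$$v_{k+1}\leq C\delta^{-2}(L^{-a/2}v_k+L^{-8}).$$
After a bounded number of iterations, and the same argument for $-h$, we obtain
\begin{equation}\label{eq:local}
\bP\big(|h(x)-F_x|>C/\log L\text{ for some }x\in U_L\big)\leq L^{-5}.
\end{equation}

We next remove the dependence on the environment near $x$. The energy $\En(h)$ is the total mean quadratic variation of $h$ along the entering walkers, so $\bE\,\En(h)\leq CL$. Use~\eqref{eq:energy} and average over positions. We find a deterministic $x_0\in U_{L/4}$ such that, for the four choices of $f$, the sum of $|\nabla h|^2$ over $\Lambda=x_0+U_{L^{1/5}}$ has expectation at most $CL^{2\eps-3/5}$ on the event that the net exists. Hence $\osc_\Lambda h\to0$ in probability. By~\eqref{eq:local}, $h(x_0)$ is then close to two independent variables $F_x$ and $F_{x'}$, so its variance tends to $0$.

Fix $\delta'>0$, and consider the square circuits around $x_0$ of radii $10k\lceil L^{1/10}\rceil\leq L^{1/5}$, $k\geq1$. On each of them, with probability at least $1/2$, all the $F_x$ are within $\delta'$ of $\bE h(x_0)$. These events are independent. By~\eqref{eq:local} and the maximum principle,
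$$\bP(|h(x_0)-\bE h(x_0)|>2\delta')\leq2L^{-5}.$$

Let $c_k=\bE E_{x_0,\omega}[(X_T-x_0)^k]$. For a walk from $y$, choose $j\in\{0,1,2,3\}$ uniformly and stop on leaving $y+\ii^j(U_L-x_0)$. Given $j$, the $k$-th quenched moment of the displacement is within $C\delta'L^k$ of $\ii^{jk}c_k$, except with probability $CL^{-5}$. The average of $\ii^{jk}$ over $j$ is zero for $k=1,2$. So for each fixed $N$, with probability tending to one, all sites of $D(0,2NL)$ are $(L,N^{-2})$-regular. Lemma~\ref{lem:steps} proves Proposition~\ref{prop:base} in this case.

\subsection*{Second case (harmonic coordinates)}

Assume now that, for every small $a>0$, $\bP(\mathcal B_L(a))>L^{-10}$ for all large $L$. We show that $\err_1(0,n)\to0$ in probability along a sequence. The second moment is treated afterwards.

For a square $Q$ whose side $s$ is a power of two, let $q(Q)=s^{-1}\sum_{x\in Q}\nabla u(x)$. Let $N_j(u)$ be the sum of $|q(Q')|^2$ over the $4^j$ dyadic subsquares $Q'$ of generation $j$. It is the squared $\ell^2(Q)$ norm of the field $M_j$ obtained by averaging $\nabla u$ over these subsquares. The next lemma is a form of the multiscale Poincar\'e inequality of~\cite{AKM}.

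\begin{lem}\label{lem:lines}
Let $u$ be any function and $\bar u$ its mean on $Q$. The average over the rows of $Q$ of $\max_{\rm row}|u-\bar u|$ is at most $C\sum_j2^{-j/2}N_j(u)^{1/2}$. The same holds for columns.
\end{lem}

\begin{proof}
For two adjacent squares of generation $j$ and side $s'$, the difference of the means of $u$ is $\frac1{s'}\sum_xg(x)\nabla_iu(x)$. Here the sum is over the two squares, $0\leq g\leq1$, and $g$ is $1/s'$-Lipschitz. Write $\nabla u=M_j+\sum_{k>j}(M_k-M_{k-1})$. The $k$-th term has mean zero on squares on which $g$ oscillates by at most $2^{j-k+1}$. So the $\ell^2$ norm $B_j$ of all these differences satisfies $B_j\leq C\sum_{k\geq j}2^{j-k}N_k^{1/2}$.

Let $u_j$ be $u$ averaged over the squares of generation $j$. The maximum of $|u_j-u_{j-1}|$ on a row is bounded by $C$ times the $\ell^2$ norm of the differences within one of $2^{j-1}$ horizontal bands. Its average over rows is at most $C2^{-j/2}B_j$. Sum over $j$.
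\end{proof}

Fix $\delta\in(0,1/2]$. Define $W(Q)=|q(Q)|^2$ for single sites, and recursively
$$W(Q)=\max\Big\{|q(Q)|^2,\ (1+\delta)^{-1}\sum_{Q'\text{ child of }Q}W(Q')\Big\}.$$
Call $Q$ {\bf flat} if $W(Q)=|q(Q)|^2$. Let $m(Q)=\sum_Q|\nabla u|^2$, and let $\frac12Q$ be the concentric square of half the side. We need three facts.

\begin{enumerate}
\item[(F1)] \emph{If $u$ is harmonic in $Q$, then $\osc_{\frac12Q}u\leq CW(Q)^{1/2}$.} Indeed $N_j\leq(1+\delta)^jW(Q)$. Lemma~\ref{lem:lines} provides two rows and two columns enclosing $\frac12Q$ on which $|u-\bar u|\leq CW(Q)^{1/2}$, and the maximum principle applies.

\item[(F2)] \emph{If moreover $Q$ is flat and large, then $u$ is within $C\delta^{1/4}|q(Q)|$ of an affine function of gradient $q(Q)/s$ on $\frac12Q$.} Indeed $v(x)=u(x)-q(Q)\cdot x/s$ has $N_j(v)=N_j(u)-N_0(u)\leq((1+\delta)^j-1)|q(Q)|^2$. So the bound of Lemma~\ref{lem:lines} for $v$ is $C\delta^{1/2}|q(Q)|$. Each horizontal or vertical band of width $\delta^{1/4}s$ then contains a line on which $|v-\bar v|\leq C\delta^{1/4}|q(Q)|$. Apply the maximum principle to $u$ in each cell of the resulting grid.

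\item[(F3)] \emph{If $W(Q)>0$, there is a branch $Q\supset Q_1\supset Q_2\supset\cdots$ of successive children containing at most $\log(m(Q)/W(Q))/\log(1+\delta)$ squares that are not flat.} Indeed $m$ is additive, $W\leq m$, and $W(Q)\leq\sum W(Q')$. Always move to a child that maximizes $W/m$. This ratio never decreases, and it gains a factor $1+\delta$ at each square that is not flat. Note that $W>0$ along this branch.
\end{enumerate}

Suppose, for a contradiction, that for some $\eps>0$ we have $\bP(\err_1(0,n)\leq\eps)\leq1-\eps$ for all large $n$. For a unit vector $\xi$, call a disc of radius $n$ centred at a site $\xi$-linear if some harmonic function is within $\eps n/5$ of $\xi\cdot x$ on the disc and its outer boundary. A disc which is both $\xi$-linear and $\ii\xi$-linear has $\err_1\leq\eps$. By rotation invariance, a large disc is $\xi$-linear with probability at most $1-\eps/2$.

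Fix a finite $(\eps/20)$-net of directions and an integer $k$. Given a square $Q$ of side $s$ and a child $Q'$, fix $k^2$ disjoint discs of radius $s/(16k)$ in $\frac12Q\setminus Q'$. Call $(Q,Q')$ {\bf straight} if these discs are all $\xi$-linear for a common $\xi$ in the net. This event has probability at most $C_\eps(1-\eps/2)^{k^2}$, and it depends only on the environment in $Q\setminus Q'$. Along a given branch, these events are therefore independent.

Let $J=\lfloor\frac1{20}\log_2L\rfloor$. There are at most $L^4$ branches of length $J$ which start from a square of side at least $L^{1/11}$ in $U_{2L}$. For $k$ large,
\begin{equation}\label{eq:branch}
\bP(\text{some such branch has at least $J/2$ straight pairs})\leq L^42^J\big(C_\eps(1-\eps/2)^{k^2}\big)^{J/2}\leq L^{-11}.
\end{equation}
Fix such a $k$. By (F2), we can then fix $\delta$ such that $(Q,Q')$ is straight whenever $Q$ is large and flat for some harmonic $u$ with $W(Q)>0$. Finally choose $a>0$ small in terms of $\delta$.

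Apply Lemma~\ref{lem:net} to $U_{2L}$, with exponent $a$ and $M=11$. With probability at least $L^{-10}/2$, the net exists and $\mathcal B_L(a)$ occurs, say for the pair $x,w$. Let $u=P_{\cdot,\omega}(H_w<T_{U_{2L}})$. Then $u(x)>L^{-a}$, and $\sum|\nabla u|^2\leq CL^{4a}$ by~\eqref{eq:uw}. Consider the sites at distance $\lceil L^{1/10}\rceil$ from the right side of $U_{2L}$, in the rows meeting $U_L$. Summing along rows, the average of $u^2$ over these sites is at most $CL^{4a+1/10-1}$. So $u(x')\leq L^{-1/3}$ at one of them.

The sites $x$ and $x'$ are at distance at least $L^{1/10}$ from $w$ and from the boundary. They are thus linked by a chain of $O(\log L)$ squares in $U_{2L}\setminus\{w\}$, whose sides are powers of two larger than $L^{1/11}$ and whose middle halves overlap. By (F1), one of them has $W(Q)\geq L^{-3a}$, and so $m(Q)/W(Q)\leq L^{8a}$. For $a$ small, the branch given by (F3) has at most $J/2$ squares that are not flat. So the event in~\eqref{eq:branch} has probability at least $L^{-10}/2$, a contradiction.

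\subsection*{From harmonic coordinates to isotropy}

The following lemma completes the proof of Proposition~\ref{prop:base}. It adapts the use of contact sets and of the Aleksandrov maximum principle for balanced environments~\cite{Law,CSW,GZ}. No ellipticity is given at large scales, and we derive it from planarity.

\begin{lem}
If $\err_1(0,n)\to0$ in probability along a sequence, then $\err(0,n')\to0$ in probability along some sequence $n'\to\infty$.
\end{lem}

\begin{proof}
Take $n'\to\infty$ with $n'/n\to0$ slowly, and use $n'$ as unit of length. The mesh of the lattice tends to $0$, and the following holds.
\begin{quote}
(M) For each fixed $R$, with probability tending to one, there is a harmonic map $\Phi$ on $D(0,R)$ with $\max|\Phi(x)-x|=o(1)$.
\end{quote}
Below, $o(1)$ refers to this limit, all other parameters being fixed. Discs are centred at sites.

\emph{Step 1: the walk is not confined to thin strips.} Call $D(z,\rho)$ {\bf $k$-thin} if, for some $x\in D(z,\rho)$ and some unit vector $\xi$,
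$$E_{x,\omega}|(X_T-z)\cdot\xi|\leq4\rho,\qquad T=T_{D(z,k\rho)}.$$
We claim that this has probability at most $Ce^{-ck}+o(1)$, with absolute constants.

Call $D(z',100\rho)$ a $\xi$-channel if, from some site $y\in D(z',11\rho)$, the walk stays in the strip $|(\cdot-z')\cdot\xi|\leq10\rho$ until it leaves the disc, with probability at least $0.99$. By (M), it then leaves through each of the two ends with probability at least $1/3$. Let $u$ be the probability of leaving the disc through these two ends. By the maximal inequality, $u\geq3/4$ all along the walk from $y$ with probability at least $0.96$. So the two ends are joined within the strip by a path on which $u\geq3/4$. If the disc were also an $\ii\xi$-channel, there would be a transversal path on which $u\leq1/4$. The two paths would meet, which is absurd. By rotation invariance, the disc is a $\xi$-channel with probability at most $1/2+o(1)$.

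Now let $D(z,\rho)$ be $k$-thin. By (M) and the maximal inequality, with probability at least $1/2$ the walk from $x$ stays in $|(\cdot-z)\cdot\xi|\leq9\rho$ until $T$. At the cost of replacing $9$ by $9.5$, we may take $\xi$ in a fixed set of $Ck$ directions. Place $ck$ disjoint discs of radius $100\rho$ along each half of the axis of this strip. If each half contained $200$ discs that are not $\xi$-channels, the probability of staying in the strip would be at most $2(0.99)^{200}<1/2$. The discs are independent, and the claim follows.

\emph{Step 2: harmonic functions are nearly constant on small discs.} Let $s>0$ and $\rho=s/k^3$, with $k$ a large absolute constant. Cover $D(0,3s)$ by $Ck^6$ discs of radius $\rho$. With probability at least $3/4-o(1)$, none is $k$-thin. By (M), from each site and for each $\xi$, the walk can then advance by at least $\rho$ in direction $\xi$, while moving by at most $(k+2)\rho$, with probability at least $c/k$. If $\xi$ points to a target at distance at least $s/100$, this move reduces the squared distance to the target by at least $\rho s/100$.

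We can thus steer the walk along a fixed self-crossing curve. So there is an absolute $c_1>0$ for which the following event has probability at least $1/2$: from any site adjacent to the circle of radius $2s$, with probability at least $c_1$, the walk traces a circuit around that circle before leaving $\{s<|y|<3s\}$. As in Lemma~\ref{lem:reg}(a), this event implies $\osc_{D(0,2s)}u\leq(1-c_1)\osc_{D(0,3s)}u$ for harmonic $u$. Disjoint annuli are independent. Hence, for all $s_0,\beta>0$ and all large $R$, with probability at least $0.9-o(1)$,
\begin{equation}\label{eq:liouville}
\osc_{D(0,s_0)}u\leq\beta\osc_{D(0,R)}u\qquad\text{for all $u$ harmonic in $D(0,R)$.}
\end{equation}

\emph{Step 3: contact points.} Suppose that $\err_2(0,1)$ does not tend to $0$ in probability. Pass to a subsequence. There are then $\beta\in(0,1)$ and $f(y)\in\{\pm\mathrm{Re}\,y^2,\pm\mathrm{Im}\,y^2\}$ such that, with probability at least $\beta$, the function $u(x)=E_{x,\omega}f(X_{T_{D(0,1)}})$ satisfies $u\leq f-4\beta$ somewhere. Work on this event, and set $f_\beta(y)=f(y)+\beta|y|^2$.

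For $|p|\leq\beta$, let $x_p$ maximize $\Psi_p=f_\beta-u-p\cdot\Phi$ on the unit disc and its outer boundary. By (M), $|u(x)-f(x)|\leq1-|x|^2+o(1)$. So $x_p$ is at distance at least $\beta/4$ from the unit circle. Since $u+p\cdot\Phi$ is harmonic, $E_{x_p,\omega}f_\beta(X_\tau)\leq f_\beta(x_p)$ for all stopping times $\tau\leq T_{D(0,1)}$.

Let $\mathcal A_N(z,\rho)$ be the event that some $x\in D(z,\rho)$ satisfies
$$E_{x,\omega}f_\beta(X_\tau-x)\leq\rho^2\qquad\text{for all stopping times }\tau\leq T_{D(z,N\rho)}.$$
It depends only on the environment in $D(z,N\rho)$, it decreases with $N$, and its probability does not depend on $z$. Fix a small $\rho$, and let $N=\lfloor\beta/(8\rho)\rfloor$. By (M), $\mathcal A_N(z,\rho)$ holds whenever $D(z,\rho)$ contains some $x_p$.

Suppose that $x_p,x_{p'}\in D(z,\rho)$, and that this disc is not $k$-thin, with $2\leq k\leq\rho^{-1/2}$. The function $g=\Psi_p(x_p)-\Psi_p$ is nonnegative. The maximality of $x_p$ and $x_{p'}$ also gives $g\geq(p-p')\cdot(\Phi-\Phi(x_{p'}))$. Hence, with $T=T_{D(z,k\rho)}$,
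$$Ck^2\rho^2\geq E_{x_p,\omega}\,g(X_T)\geq E_{x_p,\omega}\big((p-p')\cdot(X_T-x_{p'})\big)_+-o(1)\geq|p-p'|\rho/3-o(1).$$
So the set of $p$ with $x_p\in D(z,\rho)$ has diameter at most $Ck^2\rho$.

Cover the unit disc by $C\rho^{-2}$ discs $D(z,\rho)$, and let $k(z)$ be the least $k\geq2$ for which $D(z,\rho)$ is not $k$-thin. By Step 1, for $\rho$ small, all the $k(z)$ are at most $\rho^{-1/2}$ with probability at least $1-\beta/4$. Comparing areas in the variable $p$, we find that with probability at least $\beta/2$,
$$\beta^2\leq C\rho^2\sum_zk(z)^4\,\mathbf 1_{\{k(z)\leq\rho^{-1/2}\}}\,\mathbf 1_{\mathcal A_N(z,\rho)}.$$
Step 1 and the Cauchy--Schwarz inequality give $\bP(\mathcal A_N(0,\rho))\geq c_2$ eventually, where $c_2>0$ does not depend on $\rho$.

\emph{Step 4: the contradiction.} Let $\rho$ tend to $0$ slowly along the sequence, and take it as the new unit of length. Property (M) and Step 2 remain valid. Along a subsequence, $\bP(\mathcal A_N(0,1))$ converges for each $N$ to a limit $a_N$, and $a_N$ decreases to some $a_\infty\geq c_2$. Choose $J$ with $(1-c_2)^J<0.1$, then $N$ with $J(a_N-a_\infty)<0.1$, and then $s_0$ such that $D(0,s_0)$ contains $J$ disjoint discs $D(z,N)$. For any fixed $R$, with probability at least $0.8-o(1)$, one of their centres satisfies $\mathcal A_{2R}(z,1)$.

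A quarter turn changes $f$ into $-f$, so the same is true for $-f$. Let $R$ be large and $T=T_{D(0,R)}$. With positive probability, \eqref{eq:liouville} holds with $\beta/10$ in place of $\beta$, and there are $x_+,x_-\in D(0,s_0)$ with
$$E_{x_\pm,\omega}\big[\pm f(X_T)+\beta|X_T|^2\big]\leq Cs_0R .$$
Add these two inequalities and apply~\eqref{eq:liouville} to $x\mapsto E_{x,\omega}f(X_T)$. We get $2\beta R^2\leq\beta R^2+Cs_0R$, which is false for $R$ large.
\end{proof}

\section{Proof of the main result}\label{sec:all}

Let $p_n(\eps)=\bP(\err(0,n)>\eps)$. We show that a long enough run of good scales produces the next one.

\begin{prop}\label{prop:ind}
There are absolute constants $\eps_1>0$ and $\Lambda$, a power of two, with the following property. For every $\eps>0$ there is a power of two $N\geq2\Lambda$ such that, for every large power of two $K$ and all $n$ large in terms of $K$ and $\eps$, the hypothesis
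\begin{equation}\label{eq:hyp}
p_m(\eps_1)\leq K^{-10}\qquad\text{for }m=n/K,\ 2n/K,\ 4n/K,\dots,\ \Lambda n
\end{equation}
implies $p_{Nn}(\eps)\leq K^{-10}$.
\end{prop}

\begin{proof}
Let $\eps_0,\lambda$ be as in Lemma~\ref{lem:reg}, $\eps_1=\eps_0/100$ and $\Lambda\geq16\lambda^{-2}$. Put $D=D(0,n)$, $U=U_{4n}$, $\pi=\pi_U$ and $m=\lceil n/K\rceil$. Call $\gamma$ {\bf good} if
\begin{itemize}
\item $\err(z,m')\leq\eps_0$ for both $\omega$ and $\check\omega$, whenever $|z|\leq2n$ and $m\leq m'\leq\Lambda n/4$;
\item $|\langle\log\pi\rangle_{m,w}|\leq1/K$ for all $w\in m\Z^2$ with $|w|\leq2n$.
\end{itemize}
By~\eqref{eq:inherit}, the first condition follows from $CK^2$ events of the kind in~\eqref{eq:hyp}. By Lemma~\ref{lem:rev} and Proposition~\ref{prop:pi}, $\gamma$ is good with probability at least $1-CK^{-8}$ when $n$ is large.

Let $h(x)=E_{x,\omega}f(X_{T_D}/n)$, where $f(z)$ is the real or imaginary part of $z$ or $z^2$. By symmetry, $\bE h(0)=0$. The main part of the proof shows that, for some absolute $\theta>0$,
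\begin{equation}\label{eq:var}
\bE[h(0)^2]\leq CK^{-\theta}.
\end{equation}
Let $s=K^{-1/10}$. Divide $D$ into the inner cell $D(0,sn)$, the outer cell $D\setminus D(0,(1-s)n)$, and at most $CK^2$ middle cells, cut out of the remainder by a grid of mesh $m$. For a cell $B$, let $\gamma'$ be obtained by resampling the edges with tail in $B$, and let $\omega',h',\pi'$ be the corresponding objects. We estimate $h(0)-h'(0)$ when $\gamma$ and $\gamma'$ are both good.

\emph{Middle cells.} Let $z\in B$, $R=K^{1/10}m$, $D_1=D(z,R)$ and $D_2=D(z,R/\lambda)$. A \emph{passage} of the walk begins when it enters $D_1$ and ends when it next leaves $D_2$. For the walk in $\omega$ started at $0$ and killed at $T_D$, let $\nu_1$ and $\nu_2$ be the mean counting measures of the initial and final sites of the passages. Since $h'$ is $\omega$-harmonic in $D\setminus B$,
\begin{equation}\label{eq:influence}
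h(0)-h'(0)=\nu_2(h')-\nu_1(h').
\end{equation}
Observe the walk on the circles of centre $z$ and radii $R\lambda^{-j}$. By Lemma~\ref{lem:reg}(c), it moves outward with probability at least $2/5$. After each passage, it therefore leaves $D$ before returning to $D_1$ with probability at least $c(R/n)^{0.01}$. So the common mass of $\nu_1$ and $\nu_2$ is at most $CK^{0.01}$.

Let $g(x)=G_D(0,x)/\gamma_x$. Decomposing according to the last crossing of $D_2\setminus D_1$, we can write
$$\nu_i(y)=\sum_xg(x)\,k_i(x,y),\qquad i=1,2.$$
Here $x$ ranges over the sites adjacent to this annulus, and the kernels $k_i\geq0$ depend only on the rates in and next to the annulus. They are therefore the same for $\gamma$ and $\gamma'$. Replacing $g$ by $\pi'$ gives the analogous measures $\nu_i'$ for the walkers entering $U$ in the environment $\gamma'$. For these walkers $h'$ is a martingale during each passage, so $\nu_1'$ and $\nu_2'$ have the same mass and $\nu_2'(h')=\nu_1'(h')$.

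We claim that, for some $b>0$,
\begin{equation}\label{eq:ratio}
g(x)=b\,\pi'(x)\,(1+O(K^{-0.72}))\qquad\text{for }R/2\leq|x-z|\leq2R/\lambda .
\end{equation}
The function $g/\pi$ is positive and $\check\omega$-harmonic in $D(z,sn/2)$. By Lemma~\ref{lem:reg}(a) and (b), its relative oscillation on $D(z,3R/\lambda)$ is at most $C(R/sn)^{0.9}\leq CK^{-0.72}$.

Next, $u=\pi/\pi'$ is $\check\omega'$-harmonic at the sites of $U$ which are neither in $B$ nor adjacent to it. The averages of $\log u$ at scale $m$ are at most $2/K$ in absolute value. By the Harnack inequality, $u\leq C$ on $\{R/4\leq|x-z|\leq3R/\lambda\}$. By Lemma~\ref{lem:reg}(b), for $x$ in this region,
$$|u(x)-1|\leq C/K+C(m/R)^{0.9}\max_{D(x,R/100)}|u-1|.$$
Twelve iterations give $|u-1|\leq C/K$ on the region of~\eqref{eq:ratio}. This proves the claim.

Subtract $b(\nu_2'(h')-\nu_1'(h'))=0$ from~\eqref{eq:influence}, after replacing $h'$ by $h'-h'(z)$. Lemma~\ref{lem:reg}(b) gives $|h'-h'(z)|\leq CK^{-0.72}$ on $D(z,2R/\lambda)$. Therefore
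$$|h(0)-h'(0)|\leq CK^{0.01}K^{-0.72}K^{-0.72}=CK^{-1.43}.$$

\emph{The inner cell.} Identity~\eqref{eq:influence} holds with $z=0$ and $R=2sn$. The same bounds on the mass and on the oscillation of $h'$ give $|h(0)-h'(0)|\leq Cs^{-0.01}s^{0.9}$.

\emph{The outer cell.} Start the walk in this cell. Apply Lemma~\ref{lem:reg}(a) around the nearest point of the circle of radius $n$, at geometrically spaced scales between $4sn$ and $\sqrt s\,n$. Each circuit forces an exit from $D$. So the walk leaves $D$ before moving by $2\sqrt s\,n$, except with probability $Cs^c$. Hence $h$ and $h'$ are both within $Cs^c$ of $f(\cdot/n)$ on the outer cell, and $|h(0)-h'(0)|\leq Cs^c$ by the maximum principle.

The Efron--Stein inequality now gives
$$\Var h(0)\leq C\big(K^2K^{-2.86}+s^{c}+K^2K^{-8}\big),$$
which is~\eqref{eq:var}.

\emph{Conclusion.} Let $\delta>0$. If $\gamma$ is good and $|h(0)|\leq\delta$ for the four choices of $f$, then by Lemma~\ref{lem:reg}(b) all sites of $D(0,\delta n)$ are $(n,C\delta^{0.9})$-regular, with $\tau=T_D$. Combine translates of this statement with Lemma~\ref{lem:steps}. For every $\eps'>0$, we find a power of two $N'\geq2\Lambda$ and a constant $C'$, depending on $\eps'$ but not on $K$, such that
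\begin{equation}\label{eq:weak}
p_{N'n}(\eps')\leq C'K^{-\theta}.
\end{equation}

The exceptional disc in Lemma~\ref{lem:steps} allows us to improve the exponent. If $\err(z,2n)\leq\eps'$, then by~\eqref{eq:stop} all sites of $D(z,n/2)$ are $(n,24\eps')$-regular. Cover $D(0,2Nn)$ by $CN^2$ such discs. Either the centres $z$ with $\err(z,2n)>\eps'$ are all within distance $4n$ of each other, or two independent events of probability $p_{2n}(\eps')$ occur. So for every $\eps>0$ there are $\eps'>0$, a power of two $N''$ and a constant $C''$ such that
$$p_{N''n}(\eps)\leq C''p_n(\eps')^2\qquad\text{for all large }n.$$
Choose $j$ with $2^j\theta>10$. Apply this inequality $j$ times, and then~\eqref{eq:weak}. We get $p_{Nn}(\eps)\leq C_\eps K^{-2^j\theta}$, where $N$ and $C_\eps$ do not depend on $K$. This is at most $K^{-10}$ for $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:err}]
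Let $\eps\leq\eps_1$, and take $N$ and a large $K$ as in Proposition~\ref{prop:ind}. By Proposition~\ref{prop:base} and~\eqref{eq:inherit}, there are arbitrarily large $n$ such that $p_m(\eps)\leq K^{-10}$ for $m=n/K,2n/K,\dots,Nn/2$. By induction, Proposition~\ref{prop:ind} gives $p_{2^kn}(\eps)\leq K^{-10}$ for all $k\geq0$. Then~\eqref{eq:inherit} gives $p_m(24\eps)\leq K^{-10}$ for all $m\geq n$. Since $\eps$ can be taken arbitrarily small and $K$ arbitrarily large, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $R$ with $O\subset\{|z|<R/2\}$. By Theorem~\ref{thm:err}, every sequence $n\to\infty$ has a subsequence along which $\err(0,Rn)\to0$ almost surely. Fix such an environment, and starting points with $x_n/n\to z\in\overline O$. By Lemma~\ref{lem:conv}, the time-changed walk converges to Brownian motion started at $z$. Planar Brownian motion started on a Jordan curve enters its exterior immediately. So stopping on leaving $O$ is almost surely continuous at the limit, and both $X^{n,O}$ and $B^{x_n/n,O}$ converge in law to $B^{z,O}$. Compactness of $\overline O$ gives the uniformity in the starting point.
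\end{proof}

\subsection*{Concluding remarks}

Theorem~\ref{thm:main} does not identify the clock of the walk. By~\cite{To}, the exit time from an edge has a finite moment of order $s$ exactly when $s<6\alpha$, so a deterministic clock should be expected only for $\alpha\geq1/6$.

The proof gives no rate of convergence, and for this reason the quenched statement is obtained in probability and not almost surely. The predictions of~\cite{Luck,Fisher} suggest that $r(\ell)$ is of order $1/\log\ell$.

Equality of the weights is used through invariance under quarter turns. We do not treat the case in which the horizontal and vertical weights differ.

\end{document}
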